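\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{invariant}[theorem]{Invariant}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\title{Fully-Dynamic All-Pairs Maxflow in Polylogarithmic Time\\ via Downscaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized data structure for undirected unit-capacity graphs under both edge insertions and edge deletions. It returns a $(\log n)^{O(\log\log n)}$-approximation to the maxflow value between any queried pair of vertices. Its expected amortized update time and its worst-case query time are polylogarithmic, and it succeeds with high probability against an oblivious adversary. In the earlier fully-dynamic oracles that we know of, the approximation factor or the time per operation is at least $2^{\Omega(\sqrt{\log n})}$.

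The result rests on a downscaling theorem. With $c^{O(1)}$ time per update, one can maintain a graph in which large maxflow values \emph{and the number of updates} are divided by $c$, up to polylogarithmic factors. Each application slows down the updates, so the next one can afford a larger $c$, and $O(\log\log n)$ applications suffice. The main ingredient is a dynamic hierarchy of logarithmic depth in which neither the recourse nor the error on small cuts is multiplied from level to level.
\end{abstract}

\section{Introduction}

In an undirected graph $G$ with unit capacities, the maxflow value $\lambda_G(s,t)$ is the largest number of edge-disjoint paths between $s$ and $t$. An \emph{all-pairs oracle} reports this number, or an estimate of it, for any queried pair.

\paragraph{Static oracles.} For a fixed graph, little is left to gain. Exact oracles can be built in almost-linear time \cite{AKL25} and $(1+\eps)$-approximate ones in near-linear time \cite{LNPS23}. Both answer queries in polylogarithmic time.

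\paragraph{Dynamic oracles.} Under updates, exact answers are conditionally hard \cite{Dah16}. Goranci, Kyng, Probst Gutenberg, Zhao and Z\"ocklein \cite{GKPZZ26} maintain $(1+\eps)$-approximations in total time $\widetilde O_\eps(n^2)$ if all updates are insertions or all are deletions. This is polylogarithmic per update when there are $\Omega(n^2)$ updates.

Fully-dynamic oracles are slower. One can have a polylogarithmic approximation in $\widetilde O(n^{2/3})$ time \cite{CGHPS20}, or even in $O(n^{\delta})$ time for any constant $\delta>0$ \cite{GHKMZ26}. Expander hierarchies make both the approximation and the time $n^{o(1)}$ \cite{GRST21,BCK24}. Polylogarithmic time is known for deciding whether the value is at least $1$ or at least $2$ \cite{HLT01,MPY26}. For slightly larger thresholds, Jin and Sun obtain $n^{o(1)}$ time \cite{JS21}.

The approximate fully-dynamic oracles share a bottleneck. They shrink the graph in $d$ stages, pay $n^{1/d}$ per update for rebuilding, and lose at least a constant factor in each stage. No choice of $d$ brings both $n^{1/d}$ and $2^d$ below $2^{\sqrt{\log n}}$. So one may ask:
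\begin{center}
\emph{How well can all maxflow values of a fully-dynamic graph be approximated\\ in polylogarithmic time per operation?}
\end{center}

\paragraph{Our contribution.} We achieve the factor $2^{O((\log\log n)^2)}$. We are not aware of any earlier $n^{o(1)}$-approximation with polylogarithmic update and query time.

\begin{theorem}\label{thm:main}
Let $G$ be an $n$-vertex undirected multigraph with unit capacities and polynomially many edges, initially empty, undergoing edge insertions and deletions. There is a randomized data structure that, queried for any pair $s\ne t$, returns $\tilde\lambda$ with
\[
\lambda_G(s,t)\le\tilde\lambda\le(\log n)^{O(\log\log n)}\cdot\lambda_G(s,t).
\]
Updates take $\log^{O(1)}n$ expected amortized time and queries take $O(\log^3 n)$ worst-case time. Each answer is correct with high probability against an oblivious adversary.
\end{theorem}

The theorem needs neither monotone updates nor a dense graph, but it does not subsume \cite{GKPZZ26}. Our approximation is much coarser, an edge of capacity $u$ costs $u$ updates, the adversary is oblivious, and we do not treat effective resistances. Whether a polylogarithmic approximation is possible in polylogarithmic time remains open.

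\paragraph{Our approach.} In \cite{GKPZZ26}, rebuilds are rare because the updates are monotone. We use another source of stability: it takes $\Omega(\tau)$ updates to change a cut of size $\tau$ noticeably. One would thus like to keep each edge with probability about $1/c$, which divides both the flow values and the update rate by $c$. This fails in general. If $s$ and $t$ are joined by many long disjoint paths, sampling destroys all of them.

Sampling does work in a graph of minimum cut at least $c$, so we first contract the graph into components of this kind. The hard case is a long thin structure, such as a ladder, whose decomposition has logarithmic depth. We cannot afford to lose even a factor $2$ per level there, and two ideas avoid this. First, every level removes only sparse cuts, so its recourse is bounded by its size, however much the levels below it change. Second, contracting the clusters of one level does lose a factor, but afterwards every small cut is so unbalanced that a local search finds it. This resets the loss at each level, at a cost polynomial in $c$.

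\paragraph{Related techniques.} Boundary-linked clusters come from \cite{GRST21}, and flow certificates for damaged expanders from \cite{SW19}. Hierarchies that repeatedly remove sparse cuts appear in \cite{HKPW23,BBST24}. Cut edges are fed back to lower levels in \cite{HLRS26}, and they are routed away in \cite{LRW25}. Polylogarithmic-time hierarchies for connectivity are given in \cite{MPY26}. Mimicking networks for small cuts are developed in \cite{CDK21,Liu20,JS21}, and unbreakable decompositions in \cite{CLP19}. We also borrow the logarithmic method \cite{BS80}, the grouping of a spanning tree \cite{Fre85}, random contraction onto terminals \cite{Moi09}, and doubly exponential level sizes \cite{ASZ20}.

\section{Preliminaries}

Graphs are undirected multigraphs, and isolated vertices are not stored. We write $\delta_G(S)$ for the number of edges leaving $S$, and call $S$ a \emph{$k$-cut} if $\delta_G(S)\le k$. A \emph{quotient} of $G$ identifies sets of vertices into \emph{nodes} and keeps all edges between different nodes. Its cuts are therefore cuts of $G$. Given weights $w$, a graph on vertex set $X$ is \emph{$\alpha$-linked} if
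\[
\min\{w(S),w(X\setminus S)\}\le\alpha\cdot\delta(S)\qquad\text{for all }S\subseteq X.
\]
Throughout, $N$ is a large polynomial in $n$ and $L=\lceil\log_2N\rceil$. All weights and counts are $N^{O(1)}$. We use the following known results.

\begin{fact}\label{fact}
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item \cite{HLT01} A spanning forest can be maintained in $O(L^2)$ amortized time, with at most two forest edges changing per update. Its Euler tours are stored in search trees. Hence finding a component, finding its weight, and listing its next weighted element each take $O(L)$ time.
\item \cite{SW19} Given a graph with integer weights $w\ge\deg$ and an integer $h\ge1$, one can compute in time $O(hL^4w(V))$ a vertex partition with $O(L^3w(V)/h)$ edges between parts. With high probability every part induces an $h$-linked graph. (Represent $w$ by self-loops.)
\item \cite{KW20,KK26} Given a digraph and disjoint vertex sets $S,T$, one can compute in deterministic polynomial time a set of $O((|S|+|T|)^3)$ vertices that contains a minimum $(S',T')$-vertex cut for all $S'\subseteq S$ and $T'\subseteq T$. Cuts may contain vertices of $S\cup T$.
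\item \cite{LR99} In polynomial time one can find a cut minimizing $\delta(S)/\min\{w(S),w(V\setminus S)\}$ up to a factor $O(L)$.
\item \cite{Kar99} If the minimum cut is at least $c\ge L^2$ and edges are kept independently with probability $L^2/c$, then with high probability every cut keeps at least half its expected number of edges.
\end{enumerate}
\end{fact}

The time and size bounds in (b) can be enforced by repetition, and none of our time bounds depends on its parts being linked. We therefore analyze the algorithm assuming that (b) never errs.

We need three elementary lemmas. The \emph{gain} of an edge set $D$ in a component $X$ is $w(X)$ minus the largest weight of a component of $X-D$.

\begin{lemma}[Splitting]\label{lem:split}
Consider a partition of elements with nonnegative integer weights, where weights change, classes split in two, and classes merge. Let $\Delta$ be the sum of the initial weight, all weight increases, and the weights of the classes formed by merging. Then the total weight $\Sigma$ of the lighter parts of all splits is $O(L\Delta)$. If the classes are components, then deleting an edge set while no weight decreases raises $\Sigma$ by at least the gain of that set.
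\end{lemma}
\begin{proof}
A split lowers $\sum_Xw(X)\log_2w(X)$ by at least the weight of the lighter part. The other operations raise it by $O(L)$ per unit of $\Delta$. For the last claim, follow the heavier part through the deletions. Everything outside the final part was once in a lighter part.
\end{proof}

\begin{lemma}[Local routing]\label{lem:route}
Suppose $z$ tokens are placed on a graph with integer weights $w\ge\max\{1,\deg\}$, possibly infinite, and let $C\ge1$ be an integer. With $O(zC)$ accesses to the graph, one can do one of the following.
\begin{itemize}[itemsep=0pt]
\item Route at least $7z/8$ tokens along paths, so that at most $C$ paths use any edge and at most $w(x)$ paths end at any node $x$.
\item Find a set $S$ holding more than $z/8$ tokens, with $w(S)\le z$ and $\delta(S)\le3z/C$.
\end{itemize}
\end{lemma}
\begin{proof}
Give edges capacity $C$ and let each $x$ absorb $w(x)$ tokens. Compute blocking flows until no unsaturated node is within residual distance $C$ of an unrouted token. Only saturated nodes are scanned, and their total degree is at most $z$. This gives the time bound.

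Suppose more than $z/8$ tokens remain. Let $S_r$ be the set of nodes within residual distance $r$ of them. All of $S_C$ is saturated, so $w(S_C)\le z$. For $r<C$, an edge leaving $S_r$ is either saturated outwards or joins distances $r$ and $r+1$. For some $r$ there are at most $z/C$ edges of the second kind. The net flow out of $S_r$ is at most $z$, so there are then at most $2z/C$ other edges leaving $S_r$.
\end{proof}

To maintain such routings we use a \emph{ledger}. It holds \emph{requests}, each of which is pending or belongs to one of the \emph{batches} $F_1,F_2,\dots$. An \emph{event} creates a request, deletes one, or \emph{revokes} one, which makes it pending again. Let $r_a$ count the requests that are pending or in a batch after $F_a$.

A \emph{round} first discards empty batches. Then, while $r_a>2|F_a|$ for some $a$, it makes $F_a$ and all later batches pending. Finally it tries to serve the pending requests. The round \emph{succeeds} if it serves at least half of them, and these then form a new last batch. Otherwise it serves none.

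\begin{lemma}[Ledgers]\label{lem:ledger}
There are never more than $b=O(L)$ batches. The total number of requests made pending, and hence the sum of the pending counts over all successful rounds, is $O(L)$ per event.
\end{lemma}
\begin{proof}
Just before a batch is added, $r_{a-1}=|F_a|+r_a\ge\frac32r_a$ for all $a$. This bounds the number of batches. The potential $\sum_a\max\{0,r_a-|F_a|\}$ rises by at most $b+1$ per event and does not rise when a batch is added. Making $F_a$ pending moves at most $|F_a|+r_a\le3(r_a-|F_a|)$ requests, and lowers the potential by at least $r_a-|F_a|$.
\end{proof}

\section{The Algorithm}

\subsection{Maintaining Flow Values via Downscaling}

\paragraph{Statement of the Downscaling Result.} The losses in (ii) and (iii) below are independent of $c$. The running time may be a large power of $c$.

\begin{theorem}\label{thm:scale}
There is a constant $A\ge2$ with the following property. Let $L^2\le c\le N^{1/A}$, and let $G$ be an initially empty graph undergoing an oblivious sequence of $U\le N$ updates. One can maintain, in expected total time $c^AU$, a graph $G'$ on a superset of the vertices of $G$ such that for any fixed time and any pair $s,t$ of vertices of $G$:
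\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item with high probability, $\lambda_{G'}(s,t)\ge(\lambda_G(s,t)-c^A)/c$;
\item $\E\,\lambda_{G'}(s,t)\le L^A\lambda_G(s,t)/c$;
\item the expected total number of updates to $G'$ is at most $L^AU/c$.
\end{enumerate}
\end{theorem}

\paragraph{Reducing Flow Maintenance to Downscaling.} We apply the theorem repeatedly. The parameter $c$ first grows, as updates become rare, and then shrinks, as the flow value of interest becomes small.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m$ bound the number of edges. We restart after every $m$ updates and reinsert the current edges, so it suffices to handle $U\le2m$ updates.

Fix a power of two $\tau\le m$. Put $c_*=L^{2A}$, $G^{(0)}=G$, $r_0=\tau$ and $\sigma_0=1$. As long as $r_j\ge2c_*^A$, define
\[
c_j=\max\bigl\{c_*,\lfloor\min\{\sigma_j,r_j/2\}^{1/A}\rfloor\bigr\},\qquad r_{j+1}=\frac{r_j}{2c_j},\qquad\sigma_{j+1}=\sigma_j\sqrt{c_j},
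\]
and obtain $G^{(j+1)}$ from $G^{(j)}$ by Theorem~\ref{thm:scale} with parameter $c_j$ and fresh randomness. Note that $c_j^A\le r_j/2$ and $\sigma_jr_j\le\tau$.

Since $c_j\ge\min\{\sigma_j,r_j\}^{1/(2A)}$, every step multiplies $\log\sigma_j$ by at least $1+1/(4A)$ or multiplies $\log r_j$ by at most $1-1/(2A)$. So the chain ends after $J=O(\log L)$ steps, with $1\le r_J<2c_*^A$. We maintain the components of $G^{(J)}$.

By (iii), $G^{(j)}$ undergoes at most $U/\sigma_j$ updates in expectation. Step $j$ thus takes expected time $c_j^AU/\sigma_j\le c_*^AU$, which is $L^{O(1)}U$. For $N$ large enough, Markov's inequality shows that with high probability no graph gets more than $N$ updates. If one does, we stop the chain and count a failure.

If $\lambda_G(s,t)\ge\tau$, then (i) gives $\lambda_{G^{(j)}}(s,t)\ge r_j$ for all $j$ with high probability. In particular $s$ and $t$ are connected in $G^{(J)}$. On the other hand, (ii) gives
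\[
\Pr[s,t\text{ are connected in }G^{(J)}]\le\lambda_G(s,t)\prod_{j<J}\frac{L^A}{c_j}=\lambda_G(s,t)\,\frac{(2L^A)^Jr_J}{\tau}.
\]
This is at most $1/2$ once $\tau\ge\rho\lambda_G(s,t)$, for some $\rho=L^{O(\log L)}$.

Run $O(L)$ independent chains for each $\tau$. A query returns $2\tau$ for the largest $\tau$ such that all its chains connect $s$ and $t$, and returns $0$ if there is no such $\tau$. With high probability the answer lies between $\lambda_G(s,t)$ and $2\rho\lambda_G(s,t)$. It takes $O(L^2)$ connectivity queries.
\end{proof}

It remains to prove Theorem~\ref{thm:scale}. Section~\ref{sec:linked} gives a subroutine that we use twice. Section~\ref{sec:unbreak} removes the thin parts of the graph, and Section~\ref{sec:sample} contracts and samples the rest.

\subsection{Maintaining Linked Components}\label{sec:linked}

Let $Q$ be a graph with positive integer weights $w$. An \emph{operation} changes a weight by one, deletes an edge, inserts an edge inside a component, or adds a node, possibly attached by one edge. It may also \emph{merge} components by inserting edges among them. Nodes whose weight drops to zero disappear. Let $\Delta$ be as in Lemma~\ref{lem:split}, and let $E$ be the total number of edge deletions.

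\begin{lemma}\label{lem:linked}
There is $\gamma=O(L^5)$ such that for all integers $h,y\ge1$ there is a procedure as follows. It works in steps, which the caller runs at times when $w\ge\deg_Q$. A step may output a set of edges. The caller then deletes them without decreasing any weight, and these deletions count in $E$.

When no step is pending, every component is $\gamma hy$-linked. At all times, at most $\gamma\Delta/h+E/y$ edges have been output. The total time is $(hyL)^{O(1)}$ times the sum of $\Delta$ and the number of operations.
\end{lemma}
\begin{proof}
Each component remembers a \emph{core}: a subgraph that was $h$-linked at some earlier time, with its weights $w_0$ from that time. Put $w_0=0$ outside the core. Let $\ell(x)$ count the core edges at $x$ that have since been deleted. Node $x$ holds
\[
t(x)=2b\bigl(\max\{0,w(x)-w_0(x)\}+h\,\ell(x)\bigr)
\]
tokens. They are the requests of a ledger for the component, and a token is served by a path.

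To \emph{clear} a component means to give it an empty core, new tokens and a new ledger. We clear initial, new and merged components, and the lighter part of every split. Deleting an edge revokes the paths through it. Lowering $w(x)$ revokes, in each batch, one path ending at $x$, if there is one. Let $C$ be a large constant times $L^2hy$. There are two kinds of steps for a component $X$.

\emph{Rebuilding.} If $t(X)>w(X)/2$, apply Fact~\ref{fact}(b) to $X$. If one part misses at most $w(X)/(16b)$ of the weight, make it the core and replace the tokens and the ledger. This discards more than $w(X)/2$ tokens and creates at most $w(X)/8$. Otherwise output the edges between the parts. There are $O(L^3w(X)/h)$ of them, and their gain is at least $w(X)/(16b)$.

\emph{Routing.} If $t(X)\le w(X)/2$ and tokens are pending, run a round with Lemma~\ref{lem:route}. If it returns a set $S$, output the edges leaving $S$, and afterwards clear the components inside $S$ that were not cleared yet. Since $w(S)\le z\le w(X)/2$, the gain is at least $w(S)$. At most $3z/C$ edges are output, and more than $z/8$ tokens are discarded.

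\emph{Accounting.} By Lemma~\ref{lem:split}, all gains sum to $O(L\Delta)$, and the total weight cleared is $O(L\Delta)$. So rebuilding outputs $O(L^5\Delta/h)$ edges. Rebuilding creates at most a quarter of all tokens, so the number of tokens ever created is $\Theta=O(L^2\Delta+LhE)$. Routing therefore outputs at most $24\Theta/C\le\Delta/h+E/y$ edges. Each operation revokes at most $bC$ paths, so Lemma~\ref{lem:ledger} pays for the successful rounds. Every other step is paid for by its gain or by the tokens it discards.

\emph{Linkedness.} Suppose no step is pending, and let $S\subseteq X$ satisfy $w_0(S)\le w_0(X\setminus S)$. At least $w_0(S)/h$ core edges left $S$. Each of them still leaves $S$ or is counted in $\ell(S)$. Hence
\[
w(S)\le h\,\delta(S)+t(S)/(2b).
\]
All tokens are served, in at most $b$ batches, so $t(S)\le b(w(S)+C\delta(S))$. Together these give $w(S)\le(2h+C)\delta(S)$.
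\end{proof}

\subsection{Maintaining an Unbreakable Graph}\label{sec:unbreak}

\begin{theorem}\label{thm:unbreak}
In the setting of Theorem~\ref{thm:scale}, there are $K,q^*=c^{O(1)}$ and an algorithm with total time $c^{O(1)}U$ that maintains a graph $F$ through $O(L^2U)$ updates. Some nodes of $F$, designated when they are created, are vertices of $G$ and are called \emph{hubs}. After every update of $G$:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item if $\lambda_G(s,t)>K$, then $s$ and $t$ are hubs and $\lambda_F(s,t)\ge\lambda_G(s,t)-K$;
\item $\lambda_F(s,t)\le O(L^3)\cdot\lambda_G(s,t)$ for all hubs $s,t$;
\item every $c$-cut of a component of $F$ has a side that contains no hub and spans at most $q^*$ edges.
\end{enumerate}
\end{theorem}

\paragraph{Levels and Ports.} Every edge has a \emph{level} in $\{0,\dots,L\}$. Let $G_i$ consist of the edges of level less than $i$. Its components are the \emph{$i$-clusters}, maintained by Fact~\ref{fact}(a). The $0$-clusters are the vertices. The \emph{children} of an $i$-cluster $X$ are the $(i-1)$-clusters inside it, and we write $G_X=G_i[X]$.

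An \emph{end} is an edge together with one of its endpoints. We keep sets of ends $\Pi_0\supseteq\dots\supseteq\Pi_L$, where $\Pi_i$ contains the ends of all edges of level at least $i$. The \emph{ports} of an $i$-cluster are the elements of $\Pi_i$ located in it. Its \emph{inner ports} are the elements of $\Pi_{i-1}$ located in it. So its inner ports are the ports of its children, and they include its own ports.

To \emph{raise} an edge to level $i$, set its level to $i$ and add its ends to $\Pi_0,\dots,\Pi_i$. Ends stay in these sets when their edge is deleted. To \emph{reset from level $i$}, lower all edges of level at least $i$ to level $i-1$, empty $\Pi_i,\dots,\Pi_L$, and reinitialize all data of the levels $i,\dots,L$. An \emph{epoch} of a level is the time between two of its resets. During an epoch of level $i$, the sets $\Pi_{i-1}$ and $\Pi_i$ only grow, and the clusters of levels at most $i$ only split.

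\begin{algorithm}[H]
\caption{\textsc{MaintainHierarchy}}
\For{the $t$-th update, concerning edge $e$}{
Raise $e$ to level $L$; a new edge enters at this level. If the update is a deletion, remove $e$.\\
Reset from the least level $i\ge1$ such that $2^{L-i}$ divides $t$.\\
\While{a task is pending at some level $i\ge1$}{
Perform it. If it outputs edges, raise them to level $i$ one by one.}}
\end{algorithm}

The tasks are defined below and may be performed in any order.

\paragraph{Parameters.} Let $\kappa=\Theta(L^2)$ be the integer fixed in Claim~\ref{clm:ports}, and let $\alpha=L^{O(1)}$ be the linkedness provided by Task~1, which depends only on $\kappa$ and $L$. Define, in this order,
\begin{gather*}
g_k=48\kappa k+3,\qquad q_k=4kg_k,\qquad K=4q_c,\qquad q^+=\alpha K(q_K+1)+Kq_K,\\
B=q^++q_K,\qquad\Gamma=\Theta((KB)^3),\qquad W=2LKq^+\Gamma^2 .
\end{gather*}
All of these are $c^{O(1)}$. We classify clusters in three ways.
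\begin{itemize}[itemsep=0pt]
\item A cluster is \emph{small} if it has at most $B$ ports.
\item A cluster is \emph{tiny} if it has fewer than $8g_KW$ inner ports.
\item A cluster is \emph{thin} if it has at most $K/2$ ports, and is not thin if it has more than $K$. In between it keeps its previous status. When a cluster splits, the part with more ports inherits its identity and status. The other part is thin if and only if it has at most $K$ ports.
\end{itemize}
The \emph{small pieces} of an $i$-cluster $X$ are the small clusters of level less than $i$ inside $X$ that have no small ancestor of level less than $i$. A vertex of $X$ in no small piece is \emph{exposed}. \emph{Thin pieces}, and vertices exposed with respect to them, are defined in the same way.

\paragraph{Gadgets.} A quotient of $G_X$ is \emph{faithful} for a set $P$ of ends if the following holds. For every $K$-cut $S$ of $G_X$, some union of nodes contains the same elements of $P$ as $S$ and is left by at most $\delta_{G_X}(S)$ edges.

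Each small cluster stores a quotient, its \emph{gadget}, together with the node of each port. A gadget has at most $\Gamma$ nodes, and at most $\Gamma$ edges and ports together. For a vertex or a cluster without ports, it is a single node.

Let $\hat X$ be the quotient of $G_X$ in which every small piece is replaced by its gadget. We do not store $\hat X$, since each access to it can be answered with $O(L)$ connectivity queries. A gadget node has weight $\hat w=\Gamma$, and an exposed vertex has its number of ports as its weight. In both cases $\hat w$ bounds the degree and the number of inner ports of $X$ at the node.

For a set $P$ of $c^{O(1)}$ inner ports, $\textsc{Reduce}(X,P)$ works as follows. Let $Y_0$ be the set of gadget nodes that carry an element of $P$. Among the sets $Y\supseteq Y_0$ of gadget nodes of $\hat X$, find one minimizing
\[
f(Y)=2W\delta_{\hat X}(Y)+\hat w(Y),
\]
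and contract everything outside $Y$ to one node. The result has at most $\hat w(Y)\le f(Y_0)=c^{O(1)}$ edges. Finding $Y$ is a minimum cut problem with source $Y_0$ and edge capacities $2W$, in which other gadget nodes absorb $\hat w$ units and exposed vertices absorb any amount. There are at most $f(Y_0)$ augmentations, and each scans only $Y_0$ and saturated nodes. So the time is $c^{O(1)}$.

To compute the gadget of $X$, run $\textsc{Reduce}$ on its ports and take the line graph of the result. For each port, attach $K+1$ new sources and $K+1$ new sinks to the edges at its node. Apply Fact~\ref{fact}(c) and contract all edges outside the returned set. This leaves $O((KB)^3)$ edges. A vertex cut of size at most $K$ misses a source and a sink of every port, so its edges separate the corresponding ports. Hence the gadget is faithful for the ports whenever the output of $\textsc{Reduce}$ is.

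After every raise we recompute, bottom-up, the gadgets of the small clusters containing an endpoint of the raised edge. Thus every gadget of a cluster with ports is the one computed from the current $\hat X$.

\paragraph{Groups.} List the inner ports of a cluster along the Euler tour of its spanning tree. For $k\in\{c,K\}$, if there are at least $g_k$ of them, we partition the list into intervals of length in $[g_k,2g_k)$, the \emph{$k$-groups}. A raise cuts and joins tours in $O(1)$ places, so it replaces $O(1)$ groups per level.

The tour crosses a $k$-cut at most $2k$ times, so such a cut splits at most $2k$ groups. Therefore:
\begin{equation}\label{eq:groups}
\text{a $k$-cut that contains no entire $k$-group has at most $q_k$ inner ports.}
\end{equation}

\paragraph{The Tasks.} There are three tasks at level $i$. Gains are measured in inner ports.

\smallskip\noindent\emph{Task 1: link the children.} Let $Q_i$ be the graph whose nodes are the $(i-1)$-clusters with ports and whose edges are those of level exactly $i-1$. The weight of a node is its number of ports. The task is a step of Lemma~\ref{lem:linked} on $Q_i$.

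When a node of $Q_i$ splits, we attach a new node for the lighter part by a temporary edge, move its weight and edges over, and delete the temporary edge. There are no merges. By Lemma~\ref{lem:split}, within an epoch $\Delta$, $E$ and the number of operations are all $O(L|\Pi_{i-1}|)$. We choose $h=y=L^{O(1)}$ so that at most $|\Pi_{i-1}|/\kappa$ edges are output per epoch, and put $\alpha=\gamma hy$.

\smallskip\noindent\emph{Task 2: route the groups.} For each $k\in\{c,K\}$, the $k$-groups of $X$ are the requests of a ledger. If $X$ is not tiny and groups are pending, the task is a round. Divide the pending groups as evenly as possible into $8W$ parts, ignoring empty parts. For each part separately, put $W$ tokens on each of its ports and apply Lemma~\ref{lem:route} to $\hat X$ with $C=24\kappa W$.

If all calls return routings, we serve every group that has at least half of its tokens routed, and store its paths. The other groups hold at most a quarter of the tokens of their part. Group sizes differ by a factor less than $2$, so the round succeeds.

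If a call with $z$ tokens returns a set $S$, we output the edges leaving $S$. Let $\mu\ge8g_kW$ be the number of inner ports of $X$. Then
\[
z\le W\cdot2g_k\Bigl(\frac{\mu}{8Wg_k}+1\Bigr)\le\frac{\mu}{2}.
\]
The set $S$ contains at least $z/(8W)$ and at most $\hat w(S)\le z$ inner ports. So the gain is at least $z/(8W)\ge\kappa\,\delta(S)$.

Stored paths must remain paths of $\hat X$. When an edge $e$ is raised, let $\mathcal D$ consist of the small clusters of level less than $i$ that contain an endpoint of $e$, before or after the raise. We revoke every group that contains a port of a member of $\mathcal D$, or has a path using the edge of such a port, or has a path using $e$. Each edge carries at most $8WbC$ paths per ledger, so $c^{O(1)}$ groups are revoked.

This suffices. Outside $\bigcup\mathcal D$, pieces, gadgets and exposed vertices do not change. If an old path meets $\bigcup\mathcal D$, its first node that does so is contained in a member of $\mathcal D$. The path then starts at a port of that member or enters it through one. Finally, when $X$ splits, the groups of the lighter part move to new ledgers as pending requests.

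\smallskip\noindent\emph{Task 3: check a cluster.} A cluster $X$ with inner ports must be checked after a reset of its level, and after each raise of an edge with an endpoint in $X$. The check outputs at most one cut.
\begin{itemize}[itemsep=0pt]
\item If $X$ is tiny, run $\textsc{Reduce}$ on all its inner ports. For $k\in\{c,K\}$, test in the result whether some two $k$-groups are separated by a $k$-cut. If so, output it. Its gain is at least $g_k\ge\kappa k$.
\item If $X$ is thin, apply Fact~\ref{fact}(d) to its gadget, with the ports as weights. Output the cut if its ratio is at most $1/\kappa$.
\end{itemize}

\paragraph{Analysis.} We first bound the recourse and the time. These bounds do not use that gadgets are faithful. Let $n_i=\min\{2^{L-i},U\}$.

\begin{claim}\label{clm:ports}
For a suitable $\kappa=\Theta(L^2)$, we always have $|\Pi_i|\le3n_i$. Tasks raise at most $U$ edges in total, and none to level $L$. The total time is $c^{O(1)}U$.
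\end{claim}
\begin{proof}
Every output of Task 2 or 3 has gain at least $\kappa$ times its size. By Lemma~\ref{lem:split}, the gains in an epoch of level $j$ sum to $O(L|\Pi_{j-1}|)$. Including Task~1, level $j$ thus outputs at most $a_0L|\Pi_{j-1}|/\kappa$ edges per epoch, for an absolute constant $a_0$. Take $\kappa\ge32a_0L^2$.

Fix a moment between two tasks, and let $\beta$ be the largest value of $|\Pi_i|/n_i$ so far, over all $i$. Since $n_{j-1}\le2n_j$, level $j$ has output at most $\beta n_j/(16L)$ edges in each epoch. An epoch of level $i$ contains at most $n_i$ updates, and at most $2n_i/n_j$ epochs of level $j\ge i$. Only updates and outputs of levels $j\ge i$ add to $\Pi_i$. So for $i\ge1$,
\[
|\Pi_i|\le2n_i+2\sum_{j\ge i}\frac{2n_i}{n_j}\cdot\frac{\beta n_j}{16L}\le\Bigl(2+\frac{\beta}{4}\Bigr)n_i .
\]
Also $|\Pi_0|\le2n_0$. Hence $\beta\le3$. Level $j$ has at most $2U/n_j$ epochs, so at most $U$ edges are output overall. Since $n_L=1$, level $L$ outputs fewer than one edge per epoch.

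A raise costs $c^{O(1)}$ time for gadgets, groups, revocations and checks. A reset from level $i$ costs $c^{O(1)}|\Pi_{i-1}|$, because clusters without inner ports need no data. Task~1, and moving the groups of lighter parts, cost $c^{O(1)}n_i$ per epoch. Successful rounds of Task~2 are paid for by Lemma~\ref{lem:ledger}. An unsuccessful round costs $c^{O(1)}$ times its gain.
\end{proof}

In particular the while-loop ends. At that point $G_L=G$, and the $L$-clusters have no ports. We now show that the following holds then, with parameters that do not depend on the level.

\begin{invariant}\label{inv}
When no task is pending, every cluster $X$ of level at least $1$ satisfies:
\begin{enumerate}[label=(I\arabic*),itemsep=0pt]
\item for $k\in\{c,K\}$, every $k$-cut of $G_X$ has a side with at most $q_k$ inner ports;
\item if $X$ is small, its gadget is faithful for its ports;
\item if $X$ is thin, $G_X$ is $O(L^3)$-linked with the ports as weights.
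\end{enumerate}
\end{invariant}

The next claim is what makes small cuts local.

\begin{claim}\label{clm:light}
Let $X$ be an $i$-cluster and assume (I1) below level $i$. Consider either small pieces with $(k,a)=(K,q^+)$, or thin pieces with $(k,a)=(c,q_c)$. If $S$ is a $k$-cut of $G_X$ with at most $a$ inner ports, then $S$ contains no exposed vertex and meets at most $2Lka$ pieces.
\end{claim}
\begin{proof}
Call a cluster \emph{open} if it lies strictly below $X$ and is neither a piece nor below a piece. In both cases an open cluster has more than $a+q_k$ ports, and $a\ge q_k$.

Let $Y$ be open, and suppose its parent has at most $a$ inner ports in $S$. Then more than $q_k$ ports of $Y$ lie outside $S$. If $Y$ is a vertex, it is not in $S$. Otherwise (I1) shows that $S\cap Y$ has at most $q_k\le a$ inner ports of $Y$. By downward induction this applies to every open cluster.

So exposed vertices avoid $S$, and an open cluster that meets $S$ is split by $S$. As clusters are connected, $S$ splits at most $k$ clusters per level and at most $k$ pieces. A piece contained in $S$ contributes an inner port in $S$ to its parent, which is $X$ or a split open cluster. The only exception is a piece without ports, which is then the only child of $X$. Hence $S$ meets at most $k+a+(L-1)ka\le2Lka$ pieces.
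\end{proof}

\begin{proof}[Proof of Invariant~\ref{inv}]
We use induction on the level of $X$. Clusters without inner ports satisfy the invariant trivially.

\emph{A weak bound.} Let $S$ be a $K$-cut of $G_X$. It splits at most $K$ children. By (I1), each split child has a side with at most $q_K$ of its ports, and we move that side across the cut. This moves at most $Kq_K$ inner ports of $X$ and gives a cut of $Q_i$ with at most $K(q_K+1)$ edges. By Task~1, one side of the new cut has at most $\alpha K(q_K+1)$ inner ports. So one side of $S$ has at most $q^+$ inner ports. Let $S$ be that side.

By (I2), we can replace $S$ inside each small piece by a union of gadget nodes with the same ports. This gives a node set $\hat S$ of $\hat X$ with the same inner ports and $\delta(\hat S)\le\delta(S)$. By Claim~\ref{clm:light}, $\hat S$ contains no exposed vertex and $\hat w(\hat S)\le W$.

\emph{Proof of (I2).} Let $Y$ be the minimizer in $\textsc{Reduce}(X,P)$. The set $\hat S\cup Y$ is feasible, so submodularity gives $f(\hat S\cap Y)\le f(\hat S)$. Thus $\delta(\hat S\cap Y)\le\delta(\hat S)+1/2$. By integrality, $\delta(\hat S\cap Y)\le\delta(S)$. Since $\hat S\cap Y$ contains the same elements of $P$ as $S$, the output of $\textsc{Reduce}$ is faithful for $P$. This implies (I2).

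\emph{Proof of (I1).} Let $S$ as above be a $k$-cut. If $X$ is tiny, its last check used the current $\hat X$ and found no cut. As $\textsc{Reduce}$ is faithful, one side of $S$ contains no entire $k$-group.

If $X$ is not tiny, all its groups are served. Suppose $S$ contains an entire $k$-group. Then at least $g_kW/2$ paths of that group start in $\hat S$. At most $24\kappa Wk$ of them leave $\hat S$, and at most $\hat w(\hat S)\le W$ end in it. This contradicts $g_k=48\kappa k+3$. In both cases \eqref{eq:groups} gives (I1).

\emph{Proof of (I3).} The last check found no cut, so the gadget is $O(\kappa L)$-linked. By (I2), the same inequality holds for all $K$-cuts of $G_X$. Larger cuts satisfy it because $X$ has at most $K$ ports.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unbreak}]
The nodes of $F$ are the thin clusters and the hubs, which we define to be the vertices that are not thin. Its edges are those of $G$. The end at $u$ of an edge of level $\ell$ is attached to the highest thin cluster of level at most $\ell$ that contains $u$. If there is none, it is attached to the hub $u$. Loops are dropped.

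Consider a time when no task is pending. All $L$-clusters are thin. For a thin cluster $X$ of level at least $1$, let $F_X$ be $G_X$ with its thin pieces contracted. Its nodes are these pieces and the exposed vertices, which are hubs. An edge of level $\ell$ belongs to $F_X$ exactly when $X$ is the lowest thin cluster of level greater than $\ell$ containing it. So the graphs $F_X$ are the components of $F$, apart from isolated nodes.

(a) At most $K$ edges leave a thin cluster. So if $\lambda_G(s,t)>K$, then $s$ and $t$ are hubs and have the same lowest thin ancestor $X$. At most $K$ edges with an endpoint in $X$ are missing from $G_X$. Hence $\lambda_F(s,t)\ge\lambda_{G_X}(s,t)\ge\lambda_G(s,t)-K$.

(b) We may assume that $s$ and $t$ lie in the same $F_X$. Restrict a minimum $st$-cut of $G$ to $X$, and move each thin piece to the side holding most of its ports. By (I3), a piece $Y$ adds at most $O(L^3)$ times the number of cut edges in $G_Y$.

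(c) A $c$-cut of $F_X$ is a $c$-cut of $G_X$. By (I1) and Claim~\ref{clm:light}, one side has no hub and at most $2Lcq_c$ pieces. Each piece has degree at most $K$, so we can take $q^*=2Lcq_cK$.

It remains to count the updates to $F$. An end changes its node only in the following cases.
\begin{itemize}[itemsep=0pt]
\item The level of its edge changes. By Claim~\ref{clm:ports} this happens $O(LU)$ times, including resets.
\item It is a port of the lighter part of a split cluster. By Lemma~\ref{lem:split} this happens $O(Ln_i)$ times per epoch of level $i$.
\item It is a port of a cluster that changes status. This affects $O(K)$ ports. Between two changes of status, a cluster gains or loses at least $K/2$ ports, so we charge these to new ports and lighter parts. The first change is charged to the ports that the cluster started with or gained.
\end{itemize}
The total is $O(L^2U)$, and each new attachment is found with $O(L)$ connectivity queries.
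\end{proof}

\subsection{Contracting and Sampling}\label{sec:sample}

We now contract $F$ until every node contains a hub or spans more than $q^*$ edges. By Theorem~\ref{thm:unbreak}(c), the result has no $c$-cut inside a component and can be sampled. Let $U_F=O(L^2U)$ be the number of updates to $F$.

\paragraph{Cells.} Some edges of $F$ are \emph{marked}, and every inserted edge starts out marked. Let $Q$ be the graph of unmarked edges. We call its components \emph{cells}. Put $\theta=32b(2q^*+1)$ and
\[
w(x)=\deg_F(x)+\theta\cdot(\text{number of marked edges at }x).
\]
We run Lemma~\ref{lem:linked} on $Q$ with $h=16\gamma\theta$ and $y=4$, and we mark the edges that it outputs.

A cell is \emph{big} if it is a hub or has more than $q^*$ unmarked edges, and \emph{little} otherwise. Let $R$ be the graph of cells and marked edges, loops included, and let $d(x)$ be the degree of cell $x$ in $R$. When a cell splits, the heavier part keeps its identity.

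Every end of $R$ at a little cell holds $2b$ tokens, all in one ledger. A round applies Lemma~\ref{lem:route} to $R$ with $C=96b$, with weight $d(x)$ on little cells and infinite weight on big ones. If it returns a set $S$, we unmark all edges of $R$ inside $S$. We count the resulting cells as new and as formed by merging. Since $S$ has only little cells, edges at hubs stay marked, so each hub is a cell by itself.

When a big cell becomes little, we regard all its ends as detached and attached again. Detaching an end deletes its tokens and revokes the paths through its edge. If the cell is little, it also revokes one path per batch ending at that cell. After each update of $G$, we run steps and rounds until none is pending.

\begin{claim}\label{clm:cells}
Ends of $R$ are attached and detached $O(LU_F)$ times, and there are $L^{O(1)}U_F$ events and servings in the ledger. The total time is $c^{O(1)}U_F$.
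\end{claim}
\begin{proof}
Suppose a round with $z$ tokens returns $S$. Then $z/(16b)\le d(S)\le z$ and $\delta_R(S)\le z/(32b)$. So at least $z/(64b)$ edges are unmarked. The set $S$ has at most $z$ cells, all little. After unmarking, its weight is therefore at most
\[
(2q^*+1)z+\theta z/(32b)=\theta z/(16b).
\]
This is at most $4\theta$ times the number of edges unmarked.

Let $M$ be the number of edges output by Lemma~\ref{lem:linked} so far. At most $U_F+M$ edges have been unmarked. Hence
\[
\Delta\le4\theta U_F+2\theta M+4\theta(U_F+M)\qquad\text{and}\qquad E\le U_F+M.
\]
The lemma gives $M\le\Delta/(16\theta)+E/4\le\frac34U_F+\frac58M$. So $M\le2U_F$ and $\Delta=O(\theta U_F)$.

Thus $O(U_F)$ edges ever enter $R$. The lighter part of a split has at most $1/\theta$ ends per unit of weight, so splits move $O(L\Delta/\theta)=O(LU_F)$ ends. A merge moves at most $z$ ends, which is $O(L)$ per edge unmarked. A little cell never becomes big, since merged cells count as new. So changes of status at most double the count.

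Each attachment or detachment causes $L^{O(1)}$ events. Lemma~\ref{lem:ledger} pays for the successful rounds, and the edges unmarked pay for the others.
\end{proof}

\paragraph{Absorbing the Little Cells.} At every end, call $b$ of the tokens \emph{primary} and the other $b$ \emph{relays}. When nothing is pending, at most $bd(x)$ paths end at a little cell $x$. We assign these paths to distinct relays of $x$.

From a primary token, follow its path, then the path of the assigned relay, and so on. The assignment is injective and primary tokens have no predecessor. So this \emph{trail} ends at a big cell, the \emph{destination} of the token, and different trails share no token. In particular, trails use each edge at most $bC$ times in total.

We store the assignment as sequences in search trees and repair it after each update of $G$. A change to one path or one assignment affects at most one trail. By Claim~\ref{clm:cells}, primary tokens are created, deleted or given a new destination $L^{O(1)}U_F$ times.

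Give each primary token an independent random rank. Contract every little cell with $d(x)>0$ into the destination of its primary token of least rank, and call the resulting quotient $R'$. Finally, give each edge inserted into $F$ an independent coin with success probability $p=L^2/c$. The graph $G'$ consists of the edges of $R'$ whose coins succeed. Hubs keep their names, the other big cells get new names, and the other vertices of $G$ are isolated in $G'$. Neither the ranks nor the coins influence $F$, $R$ or the trails.

\begin{proof}[Proof of Theorem~\ref{thm:scale}]
(i) We may assume $\lambda_G(s,t)>K$. Then $s$ and $t$ are hubs, and they lie in different nodes of the quotient $R'$. So $\lambda_{R'}(s,t)\ge\lambda_F(s,t)\ge\lambda_G(s,t)-K$. Contractions stay within components of $F$, and every non-isolated node of $R'$ contains a big cell. By Theorem~\ref{thm:unbreak}(c), the component of $s$ in $R'$ has minimum cut greater than $c$. Fact~\ref{fact}(e) now gives $\lambda_{G'}(s,t)\ge\frac p2(\lambda_G(s,t)-K)$ with high probability.

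(ii) We may assume that $s$ and $t$ are hubs. Take a minimum $st$-cut of $F$ and move every cell to the side holding most of its weight. Hubs do not move. Cells are $64\gamma^2\theta$-linked, and every marked end has weight at least $\theta$. So we obtain an $st$-cut $S$ of $R$ with
\[
\delta_R(S)\le(1+64\gamma^2)\,\lambda_F(s,t).
\]
Next, move each little cell to the side of the big cell that absorbs it. Suppose $z_x$ of the $bd(x)$ trails of cell $x$ end on the other side. Then $x$ moves with probability $z_x/(bd(x))$, and moving it adds at most $d(x)$ edges to the cut. Each of these trails crosses the cut, so $\sum_xz_x\le bC\delta_R(S)$. The expected size of the resulting cut of $R'$ is thus at most $(1+C)\delta_R(S)$. Sampling multiplies this by $p$, and Theorem~\ref{thm:unbreak}(b) completes the bound.

(iii) Consider one update of $G$ and a little cell that has $d$ ends before it and $d'$ ends after it. Suppose $z$ of its primary tokens are created, deleted or given a new destination. The cell is absorbed by a different big cell only if one of these $z$ has the least rank among all its old and new primary tokens. This has probability at most $z/(b\max\{d,d'\})$, and it moves at most $\max\{d,d'\}$ ends. The expected number of ends moved is therefore at most $z/b$. Together with Claim~\ref{clm:cells}, this shows that $R'$ undergoes $L^{O(1)}U$ updates in expectation. Each of them reaches $G'$ with probability $p$.

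The expected total time is $c^{O(1)}U$ by Theorem~\ref{thm:unbreak} and Claim~\ref{clm:cells}. All exponents are absolute constants, so a large enough $A$ satisfies every bound in the theorem.
\end{proof}

\end{document}
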